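\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{mthm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[prop]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\g}{\mathsf{g}}
\renewcommand{\d}{\mathsf{d}}
\newcommand{\s}{\mathsf{s}}
\renewcommand{\k}{\mathsf{k}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\indic}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}

\title[Sharp log-Sobolev inequalities for Coulomb and Riesz energies]{Sharp logarithmic Sobolev inequalities for Coulomb and Riesz energies and generation of chaos at low temperature}
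\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that in every dimension $\d\ge2$, the excess of the quadratically confined Coulomb energy is at most half of its dissipation. The same holds for the Riesz energies with $\d-1\le\s<\d$, and the constant is sharp. This zero-temperature logarithmic Sobolev inequality was known on the line, where it follows from displacement convexity. We replace convexity by a variational argument that removes mass from the measure, combined with a maximum principle outside its support.

Through self-similar coordinates, we obtain two results without confinement. First, solutions of the porous medium equation with fractional pressure converge to the Barenblatt profile at the optimal rate, for the above exponents and in all dimensions. Second, the planar Coulomb gas generates chaos from any configuration of distinct points with bounded second moment, at inverse temperatures $1\ll\beta\le N^{2-\ep}$. This range contains the random matrix scale. In particular, the Langevin dynamics of the Ginibre ensemble approaches the circular law in a time independent of $N$.
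\end{abstract}

\maketitle

\section{Introduction}

The overdamped dynamics of the repulsive log/Riesz gas in $\R^\d$, $\d\ge2$, are given by
\begin{equation}\label{eq:SDE}
dx_i=-\frac1N\sum_{j\ne i}\nabla\g(x_i-x_j)\,dt+\sqrt{\frac2\beta}\,dW_i,\qquad x_i|_{t=0}=x_i^\circ,\qquad 1\le i\le N.
\end{equation}
Here the $W_i$ are independent Brownian motions, $\beta$ is the inverse temperature, and
\[
\g(x)=\begin{cases}-\log|x|,&\s=0,\\ \frac1\s|x|^{-\s},&0<\s<\d.\end{cases}
\]
The Coulomb case is $\s=\d-2$. We are interested in low temperatures, meaning that $\beta\to\infty$ with $N$. The mean-field equation is then
\begin{equation}\label{eq:MF}
\partial_t\mu=\div(\mu\nabla\g*\mu),
\end{equation}
which for $\s>\d-2$ is the porous medium equation with fractional pressure \cite{CV11a}.

The modulated energy \cite{Due16,Ser20} and the modulated free energy \cite{BJW19} show that a system starting close to a regular mean-field solution stays close to it. \emph{Generation of chaos} asks for more: the dynamics should create this closeness when it is initially absent. Rosenzweig and Serfaty \cite{RS23} reduced this question to a logarithmic Sobolev inequality (LSI) uniform in $N$, which they verified for $\d=1$ by convexity. In \cite{RS24}, the starting point of the present paper, they removed the need for confinement by passing to self-similar coordinates. In discussing conservative flows, they also observed that there was no apparent route to generation of chaos through the modulated energy alone \cite[Remark 1.3]{RS24}.

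Uniform LSIs at fixed $\beta$ have since been obtained for the planar Coulomb gas \cite{Ros26} and for Coulomb gases on the torus \cite{GLNW26}. See also \cite{BM26} for spectral gaps, and \cite{LG26} for temperature-uniform particle approximations of Coulomb flows with a prescribed target.

Less is known at the scale $\beta\asymp N$ of random matrix theory, where the planar dynamics were studied by Bolley, Chafa\"i and Fontbona \cite{BCF18}. For the Ginibre ensemble, Chafa\"i \cite{Cha26} recently found an optimal Poincar\'e inequality. Such an inequality acts on the $\chi^2$ divergence, which is at least $e^{cN^2}$ for macroscopically non-equilibrium data. It therefore does not give relaxation in a time of order one.

At low temperature, the entropy is negligible at leading order, and relaxation has to come from a functional inequality for the energy itself. We prove this inequality with its sharp constant, and we show that very little noise is needed to transfer it to the planar particle system.

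\subsection{Energy, dissipation, and modulated energy}

For a nonnegative measure $\mu$, set $h_\mu\coloneqq\g*\mu$ and
\[
\Wc(\mu)\coloneqq\frac12\int h_\mu\,d\mu,\qquad
\Ec(\mu)\coloneqq\Wc(\mu)+\frac12\int|x|^2d\mu,\qquad
\Dc(\mu)\coloneqq\int|\nabla h_\mu+x|^2d\mu .
\]
Suppose that $\d-2\le\s<\d$, and put $\k\coloneqq\s+2-\d\in[0,2)$. Among probability measures, $\Ec$ has a unique minimizer $\mu_\infty$, the Barenblatt profile. It is a multiple of $(R^2-|x|^2)_+^{\k/2}$ for a suitable $R$ \cite{CV11b,BIK15}. In the Coulomb case it is the uniform law on the unit ball, so for $\d=2$ it is the circular law.

For a configuration $X_N$ of distinct points, the corresponding energy is
\[
\Ec_N(X_N)\coloneqq\frac1{2N^2}\sum_{i\ne j}\g(x_i-x_j)+\frac1{2N}\sum_i|x_i|^2 .
\]
The excess $\Ec_N(X_N)-\Ec(\mu_\infty)$ is the modulated energy of $X_N$ with respect to $\mu_\infty$, plus a nonnegative contribution from the points outside $\supp\mu_\infty$.

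The inequality in question is $\Ec(\mu)-\Ec(\mu_\infty)\le C\Dc(\mu)$, an inequality of Polyak--\L ojasiewicz type. For $\d=1$ and $\s=0$, it is the free LSI of Voiculescu and Biane \cite{Voi98,Bia03}; see also \cite{LP09}. Carrillo, Huang, Santos and V\'azquez \cite{CHSV15} proved it for Riesz energies on the line and deduced a rate of convergence for \eqref{eq:MF}, leaving higher dimensions open. These results reflect the convexity of $\g$ on a half-line. For $\d\ge2$, the potential is concave in the tangential directions, and $\Ec$ is not displacement convex. Coulomb transport inequalities do hold in all dimensions \cite{CHM18}, but they bound the energy from below, and here an upper bound is needed.

\subsection{Self-similar coordinates at low temperature}

We use the change of frame of \cite{RS24}, with the scaling dictated by the interaction as in \cite{CV11b}:
\begin{equation}\label{eq:ss}
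\tau\coloneqq\frac{\log(1+(\s+2)t)}{\s+2},\qquad \xi\coloneqq e^{-\tau}x,\qquad \bar\mu^\tau(\xi)\coloneqq e^{\d\tau}\mu^t(e^\tau\xi).
\end{equation}
Since $dt=e^{(\s+2)\tau}d\tau$ and $\nabla\g$ is homogeneous of degree $-\s-1$, equation \eqref{eq:MF} becomes
\begin{equation}\label{eq:MFss}
\partial_\tau\bar\mu=\div\big(\bar\mu(\nabla h_{\bar\mu}+\xi)\big).
\end{equation}
This is the gradient flow of $\Ec$, and its dissipation is $\Dc$. When $\s=0$, the scaling is also that of Brownian motion. The system \eqref{eq:SDE} then becomes, with new Brownian motions and the same $\beta$,
\begin{equation}\label{eq:SDEss}
d\xi_i=-\Big(\frac1N\sum_{j\ne i}\nabla\g(\xi_i-\xi_j)+\xi_i\Big)d\tau+\sqrt{\frac2\beta}\,d\widetilde W_i .
\end{equation}
For $\d=2$ and $\beta=2N$, the invariant measure of \eqref{eq:SDEss} is the eigenvalue law of the complex Ginibre ensemble.

\subsection{Main results}

Our first result is the functional inequality.

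\begin{mthm}\label{thm:LSI}
Let $\d\ge2$, and suppose that $\s=\d-2$ or $\d-1\le\s<\d$. Let $\mu$ be a bounded, compactly supported probability density with $\nabla h_\mu\in L^2_{\mathrm{loc}}$. Then
\begin{equation}\label{eq:LSI}
\Ec(\mu)-\Ec(\mu_\infty)\le\frac12\Dc(\mu).
\end{equation}
Equality holds for every translate of $\mu_\infty$.
\end{mthm}

The hypotheses on $\mu$ are only qualitative, and the one on $\nabla h_\mu$ is automatic in the Coulomb case.

\begin{cor}\label{cor:PDE}
Let $\d,\s$ be as in Theorem \ref{thm:LSI}, and let $\mu^t$ be a weakly continuous curve of probability densities solving \eqref{eq:MF} in the sense of distributions. Assume that on bounded time intervals $\mu^t$ is bounded and has bounded support, and that $\nabla h_\mu\in L^2_{\mathrm{loc}}([0,\infty)\times\R^\d)$. Then, for all $t\ge0$,
\[
\Ec(\bar\mu^\tau)-\Ec(\mu_\infty)\le\big(1+(\s+2)t\big)^{-\frac2{\s+2}}\big(\Ec(\mu^0)-\Ec(\mu_\infty)\big),
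\]
with equality for the translated Barenblatt solutions.
\end{cor}

The weak solutions constructed in \cite{CV11a} from bounded, compactly supported data satisfy these assumptions. Their convergence to $\mu_\infty$, without a rate, was shown in \cite{CV11b}. In the Coulomb case, convergence can also be obtained by other means \cite{BLL12,SV14}. To our knowledge, no rate was known for general data when $\d\ge2$ and $\s>\d-2$.

Our second result concerns the particles. It makes no assumption on the energy or the entropy of the initial state.

\begin{mthm}\label{thm:chaos}
Let $\d=2$, $\s=0$, $N\ge2$ and $2\le\beta<\infty$. Let $x_1^\circ,\dots,x_N^\circ$ be any distinct points with $\frac1N\sum_i|x_i^\circ|^2\le M$. Then \eqref{eq:SDE} has a unique global strong solution $X_N^t$, and for all $t\ge4$,
\begin{equation}\label{eq:chaos}
\E\Big[\Ec_N\Big(\frac{X_N^t}{\sqrt{2t+1}}\Big)\Big]-\Ec(\mu_\infty)\le C\,\mathsf{r},\qquad
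\mathsf{r}\coloneqq\frac1t+\frac1\beta+\frac{(\log N)^2\sqrt{\beta\log\beta}}{N},
\end{equation}
where $C$ depends only on $M$. Moreover, for every $\varphi\in C_c^1(\R^2)$,
\begin{equation}\label{eq:linstat}
\E\bigg|\frac1N\sum_i\varphi\Big(\frac{x_i^t}{\sqrt{2t+1}}\Big)-\int\varphi\,d\mu_\infty\bigg|^2\le C\big(\|\nabla\varphi\|_{L^2}^2+\|\nabla\varphi\|_{L^\infty}^2\big)\,\mathsf{r}.
\end{equation}
Equivalently, the confined system \eqref{eq:SDEss} satisfies these bounds for $\tau\ge2$, with $e^{-2\tau}$ in place of $1/t$.
\end{mthm}

Thus chaos is generated whenever $1\ll\beta\le N^{2-\ep}$, and $t$ and $N$ may tend to infinity in any manner. By conditioning, the theorem also covers random initial data that satisfy its hypotheses almost surely.

We add some remarks on the scope of these results.

\begin{remark}\label{rem:noise}
Theorem \ref{thm:chaos} fails without noise, because collinear points remain collinear. In fact, the rescaled zeros of a Hermite polynomial, placed on a line, form a critical point of $\Ec_N$ that is far from $\mu_\infty$. Any discrete version of \eqref{eq:LSI} therefore needs an error term. Such a version is Proposition \ref{prop:discrete}, and the noise serves only to control its error term.
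\end{remark}

\begin{remark}
The Coulomb exponent is a threshold. Suppose that $\d\ge3$ and $\d-3\le\s<\d-2$, and let $\nu$ minimize $\Ec$ among probability measures on a hyperplane through the origin. It has a bounded density on that hyperplane. Hence $\nabla h_\nu+x$ is continuous on $\R^\d$, and it vanishes on $\supp\nu$. Along mollifications of $\nu$, we have $\Dc\to0$ while $\Ec$ stays away from its minimum. So \eqref{eq:LSI} fails with any constant.
\end{remark}

\begin{remark}
We do not treat the range $\d-2<\s<\d-1$, where Lemma \ref{lem:Kato} breaks down. The particle result is proved only for the planar Coulomb gas, and we do not expect the last term of $\mathsf r$ to be optimal.
\end{remark}

\subsection{Method of proof}

Suppose that $\mu$ violates \eqref{eq:LSI}. We extend the deficit in \eqref{eq:LSI} to measures of any mass and minimize it over all $0\le\nu\le\mu$. A minimizer satisfies a pointwise inequality on its support. Every term in that inequality is harmonic off the support, except for $\frac12|\nabla h_\nu|^2$. The combination of a minimization with a maximum principle for its first variation comes from the work of Eiderman, Nazarov and Volberg on Riesz transforms \cite{ENV14}.

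The function $|\nabla h_\nu|^2$ is subharmonic off the support, but it decays too fast to be seen at infinity. We replace it by a minorant $\phi(\nabla h_\nu)$ that is still subharmonic and decays exactly like the potential. Comparing coefficients at infinity then gives a contradiction, with no loss in the constant.

The function $\phi$ is a Legendre transform of the exterior Barenblatt potential. In the Coulomb case it is a power or a logarithm, and its subharmonicity is classical \cite{SW60}. In the Riesz case we construct it in the extension of \cite{CS07}, guided by Dirichlet's formula for the potential of an ellipsoid.

For Theorem \ref{thm:chaos}, we apply the inequality to charges smeared over disjoint discs. The resulting error counts close pairs. We bound it by the Fisher information, using Melnikov's curvature identity \cite{Mel95}. That identity also underlies the many-particle Hardy inequalities of \cite{HHLT08}.

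\subsection{Organization of paper}

Section \ref{sec:removal} contains the variational argument. Section \ref{sec:main} proves Theorem \ref{thm:LSI}, first in the Coulomb case and then in the Riesz case, and deduces Corollary \ref{cor:PDE}. Section \ref{sec:chaos} proves Theorem \ref{thm:chaos}. Throughout, $\g(r)$ denotes the value of $\g$ at distance $r$.

\section{Reduction to a pointwise inequality}\label{sec:removal}

\subsection{Equilibrium measures of arbitrary mass}

For a density $\mu$ of mass $m$, symmetrization gives the virial identity
\begin{equation}\label{eq:virial}
\int x\cdot\nabla h_\mu\,d\mu=-\s\Wc(\mu)-\frac{m^2}2\indic_{\s=0}.
\end{equation}
Let $e(m)$ be the minimum of $\Ec$ over nonnegative measures of mass $m$. The minimizer is a multiple of $(R^2-|x|^2)_+^{\k/2}$, and its potential $h$ satisfies $h+\frac12|x|^2\ge c$ for a constant $c$, with equality on the support \cite{CV11b,BIK15}.

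Suppose that $\s>0$. The second moment of the minimizer is $M_2=\d mR^2/(\s+4)$. Since $\nabla h=-x$ on the support, \eqref{eq:virial} gives $\s\Wc=M_2$. From $mc=2\Wc+\frac12M_2$ we get $c=\d R^2/(2\s)$. Equating this with $h(0)$, which is a beta integral, determines the mass. Differentiating $e(m)=\frac{\s+2}{2\s}M_2$ then gives $e'(m)$:
\begin{equation}\label{eq:mass}
m=\frac{\Gamma(\frac\d2+1)}{\Gamma(1-\frac\k2)\Gamma(\frac\s2+2)}R^{\s+2},\qquad e'(m)=\frac{\d}{2\s}R^2.
\end{equation}
For $\d=2$ and $\s=0$, a direct computation gives $m=R^2$ and $e(m)=\frac38m^2-\frac14m^2\log m$. In the Coulomb case we therefore have, for every $\d\ge2$,
\begin{equation}\label{eq:massC}
R=m^{1/\d},\qquad e'(m)=m\g(R)+\tfrac12R^2.
\end{equation}

By \eqref{eq:virial}, inequality \eqref{eq:LSI} is equivalent to
\begin{equation}\label{eq:reduced}
\frac12\int|\nabla h_\mu|^2d\mu-(\s+1)\Wc(\mu)-\frac12\indic_{\s=0}+e(1)\ge0.
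\end{equation}

\subsection{Removal of mass}

We state the variational step for a general kernel, since it will be used both in $\R^\d$ and in $\R^{\d+1}$. Let $\mu$ be a bounded probability density with compact support $S\subset\R^n$. Let $G$ be a symmetric kernel that is $C^1$ off the diagonal near $S\times S$ and satisfies there
\begin{equation}\label{eq:kernel}
|G(z,z')|+|\nabla G(z,z')|\le C|z-z'|^{1-n}.
\end{equation}
Let $\Theta\in C^1(\R^n)$, and let $b\in C([0,1])\cap C^1((0,1])$ with $b(0)=0$. For a density $0\le\nu\le\mu$ of mass $m$, put $h\coloneqq\int G(\cdot,z')\,d\nu(z')$ and
\[
J(\nu)\coloneqq\int\Theta(\nabla h)\,d\nu-\frac{\s+1}2\int h\,d\nu+b(m).
\]
For $\nu\ne0$, the first variation of $J$ is
\begin{equation}\label{eq:Psi}
\Psi\coloneqq\Theta(\nabla h)+T-(\s+1)h+b'(m),\qquad T(z')\coloneqq\int\nabla\Theta(\nabla h(z))\cdot\nabla_zG(z,z')\,d\nu(z).
\end{equation}
By \eqref{eq:kernel}, the functions $h$, $\nabla h$, $T$ and $\Psi$ are continuous near $S$.

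\begin{lemma}\label{lem:removal}
If $\max_{\supp\nu}\Psi\ge0$ for every nonzero $0\le\nu\le\mu$, then $J(\mu)\ge0$.
\end{lemma}

\begin{proof}
The set $\{0\le\nu\le\mu\}$ is weak-$*$ compact in $L^\infty(S)$. By \eqref{eq:kernel}, weak-$*$ convergence in this set implies uniform convergence of $h$ and $\nabla h$ on $S$. Hence $J$ is continuous. For $\ep>0$, let $\nu$ minimize $J(\nu)+\ep m$.

Suppose that $\nu\ne0$. For continuous $0\le\varphi\le1$ and $0\le t\le1$, the density $(1-t\varphi)\nu$ is admissible. Differentiating at $t=0^+$ gives $\int\varphi(\Psi+\ep)\,d\nu\le0$. Since $\Psi$ is continuous, $\Psi\le-\ep$ on $\supp\nu$, contrary to the hypothesis. Thus $\nu=0$, and $J(\mu)+\ep\ge J(0)=0$. Let $\ep\to0$.
\end{proof}

\section{Proof of the inequality}\label{sec:main}

\subsection{The Coulomb case}

We prove a stronger statement, in which large values of the field are counted only linearly. This is the form needed in Section \ref{sec:chaos}. Define
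\begin{equation}\label{eq:Huber}
\Theta(p)\coloneqq\max_{0\le r\le1}\big(r|p|-\tfrac12r^2\big)=\begin{cases}\frac12|p|^2,&|p|\le1,\\ |p|-\frac12,&|p|\ge1.\end{cases}
\end{equation}
Since $\Theta(p)\le\frac12|p|^2$, the next proposition implies \eqref{eq:reduced}.

\begin{prop}\label{prop:Coulomb}
Let $\s=\d-2\ge0$. Every bounded, compactly supported probability density $\mu$ satisfies
\[
\int\Theta(\nabla h_\mu)\,d\mu-(\s+1)\Wc(\mu)-\frac12\indic_{\s=0}+e(1)\ge0.
\]
\end{prop}

\begin{proof}
We apply Lemma \ref{lem:removal} with $G(x,x')=\g(x-x')$ and $b(m)=e(m)-\frac12m^2\indic_{\s=0}$. Fix a nonzero $0\le\nu\le\mu$ with mass $m$ and support $K$. Suppose, for a contradiction, that $\Psi\le-\ep<0$ on $K$. Set
\[
\phi(p)\coloneqq\inf_{r>0}\big(m\g(r)+r|p|\big)=\begin{cases}\frac{\s+1}\s m^{\frac1{\s+1}}|p|^{\frac\s{\s+1}},&\s>0,\\[2pt] m\log(|p|/m)+m,&\s=0.\end{cases}
\]
Taking $r=m^{1/\d}\le1$ and using \eqref{eq:massC} and \eqref{eq:Huber}, we get $\phi\le e'(m)+\Theta$. Therefore
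\[
P\coloneqq\phi(\nabla h)+T-(\s+1)h-m\indic_{\s=0}\le\Psi\le-\ep\qquad\text{on }K.
\]

The function $P$ is upper semicontinuous on $\R^\d$, and $h$ and $T$ are harmonic off $K$. For a harmonic function $h$, the function $|\nabla h|^{(\d-2)/(\d-1)}$ is subharmonic when $\d\ge3$ \cite{SW60}, and $\log|\nabla h|$ is subharmonic when $\d=2$. Hence $P$ is subharmonic off $K$.

As $|x|\to\infty$, we have
\[
h=m\g(x)+O(|x|^{-\s-1}),\qquad |\nabla h|\sim m|x|^{-\s-1},\qquad T=O(|x|^{-\s-1}).
\]
The leading terms of $P$ cancel, so that $P=o(|x|^{-\s})$.

If $\s>0$, choose $c>0$ with $ch\le\ep$ on $K$. The function $P+ch$ is subharmonic off $K$, nonpositive on $K$, and tends to $0$ at infinity. By the maximum principle, it is nonpositive everywhere. But $P+ch\sim cm\g(x)>0$ at infinity, a contradiction.

If $\s=0$, then $P+ch\to-\infty$ at infinity for each $c>0$. Hence $P+ch\le-\ep+c\max_Kh$ everywhere. Letting $c\to0$ gives $P\le-\ep$, which contradicts $P=o(1)$.
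\end{proof}

\subsection{The Riesz case}

Now let $\d-1\le\s<\d$, so that $1\le\k<2$ and $\s>0$. We write $z=(x,y)\in\R^{\d+1}$ and consider the operator
\[
\Lc\coloneqq\Delta_x+\partial_y^2+\frac{\k-1}y\partial_y
\]
on functions that are even in $y$. On $\{y=0\}$ it acts as $\Delta_x+\k\partial_y^2$. Its fundamental solution is, up to a constant \cite{Wei53},
\begin{equation}\label{eq:G}
G(z,z')\coloneqq\int_{[-1,1]}\g\Big(\sqrt{|x-x'|^2+y^2+y'^2-2\vartheta yy'}\Big)\,\pi_\k(d\vartheta).
\end{equation}
Here $\pi_\k$ is the probability measure proportional to $(1-\vartheta^2)^{(\k-3)/2}d\vartheta$ if $\k>1$, and $\pi_1=\frac12(\delta_1+\delta_{-1})$. In each of $z$ and $z'$, the kernel $G$ is even in the last coordinate. It is smooth and $\Lc$-harmonic in each variable away from $z'=(x,\pm y)$.

On compact subsets of $\{y,y'>0\}$, the kernel satisfies \eqref{eq:kernel} with $n=\d+1$. For $\k=1$ this is clear. For $\k>1$, the expression under the square root equals $|z-z'|^2+2yy'(1-\vartheta)$, and
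\[
\int_0^\infty(r^2+t)^{-\frac{\s+1}2}\,t^{\frac{\k-3}2}dt=Cr^{-\d}.
\]

We first construct the analogue of $\phi$. Fix $m>0$, and let $R$ be given by \eqref{eq:mass}. For $u,\lambda>0$, put
\[
\gamma(u)\coloneqq\frac{(\s+2)m}{2}(R^2+u)^{-\d/2}u^{-\k/2},
\]
\[
\alpha_0(\lambda)\coloneqq\frac12\int_\lambda^\infty\gamma(u)\,du,\qquad
\alpha_1(\lambda)\coloneqq\int_\lambda^\infty\frac{\gamma(u)}{R^2+u}\,du,\qquad
\alpha_2(\lambda)\coloneqq\int_\lambda^\infty\frac{\gamma(u)}u\,du.
\]
Evaluating two beta integrals and using \eqref{eq:mass}, we find
\begin{equation}\label{eq:alpha0}
\alpha_1(0^+)=1,\qquad\alpha_0(0^+)=\frac{\d}{2\s}R^2=e'(m),\qquad\alpha_2(0^+)=\infty.
\end{equation}
Integrating the identity $-2\gamma'=\gamma\cdot\big(\frac{\d}{R^2+u}+\frac\k u\big)$ gives
\begin{equation}\label{eq:trace}
\d\alpha_1+\k\alpha_2=2\gamma.
\end{equation}
For $(p,q)\in\R^\d\times\R$ and $\delta>0$, define
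\[
F_\lambda(p,q)\coloneqq\alpha_0(\lambda)+\frac{|p|^2}{2\alpha_1(\lambda)}+\frac{q^2}{2\alpha_2(\lambda)},\qquad\phi_\delta\coloneqq\inf_{\lambda\ge\delta}F_\lambda.
\]

\begin{lemma}\label{lem:Kato}
The function $\phi_\delta$ is continuous, and
\begin{equation}\label{eq:phiasy}
\phi_\delta(p,q)\sim\tfrac{\s+1}\s m^{\frac1{\s+1}}|(p,q)|^{\frac\s{\s+1}}\qquad\text{as }(p,q)\to0.
\end{equation}
Let $h$ be even in $y$ and smooth near $z_0$, with $\Lc h=0$ there. Then there is a function $\psi$, smooth near $\nabla h(z_0)$ and even in $q$, such that $\psi\le\phi_\delta$ near $\nabla h(z_0)$, with equality at that point, and such that $\Lc[\psi(\nabla h)]\ge0$ near $z_0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the minimizing parameter.} Set $a_1\coloneqq\alpha_1\sqrt{R^2+\lambda}$ and $a_2\coloneqq\alpha_2\sqrt\lambda$. Then
\[
\partial_\lambda F_\lambda=\frac{\gamma(\lambda)}2\Big(\frac{|p|^2}{a_1^2}+\frac{q^2}{a_2^2}-1\Big).
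\]
Changing variables in the integrals, we have, up to a positive constant,
\begin{align*}
a_1&=(R^2+\lambda)^{\frac{1-\d}2}\int_1^\infty t^{-\frac\d2-1}\big((R^2+\lambda)t-R^2\big)^{-\frac\k2}dt,\\
a_2&=\lambda^{\frac{1-\k}2}\int_1^\infty(R^2+\lambda t)^{-\frac\d2}t^{-\frac\k2-1}dt.
\end{align*}
Since $\k\ge1$, both functions have negative derivatives, and both tend to $0$ at infinity. So for $(p,q)\ne0$, the function $\partial_\lambda F_\lambda$ has at most one zero. Where this zero exists, it is the minimizer and depends smoothly on $(p,q)$. If there is no zero in $[\delta,\infty)$, then $\phi_\delta=F_\delta$ near $(p,q)$. In particular, $\phi_\delta$ is continuous away from $0$.

As $\lambda\to\infty$, we have $\alpha_0\sim\frac{(\s+2)m}{2\s}\lambda^{-\s/2}$ and $\alpha_1,\alpha_2\sim m\lambda^{-(\s+2)/2}$. For small $(p,q)$, the minimizer therefore satisfies $|(p,q)|\sim m\lambda^{-(\s+1)/2}$, which gives \eqref{eq:phiasy}. Since $\phi_\delta(0)=0$, this also gives continuity at $0$.

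\emph{Step 2: choice of $\psi$.} Write $(p,q)=\nabla h$, $H=\nabla^2h$ and $\kappa=q/y$. By continuity it suffices to compute at $y\ne0$. Differentiating $\Lc h=0$ gives $\Lc p=0$ and $\Lc q=(\k-1)q/y^2$. Hence, for any smooth $\psi$,
\begin{equation}\label{eq:chain}
\Lc[\psi(\nabla h)]=\tr(H\,\nabla^2\psi\,H)+(\k-1)\frac{q\,\partial_q\psi}{y^2},\qquad \tr H+(\k-1)\kappa=0.
\end{equation}

If $\nabla h(z_0)=0$, take $\psi=0$. Suppose next that $\nabla h(z_0)\ne0$ and that $\partial_\lambda F_\lambda$ has no zero in $[\delta,\infty)$ at this point. Then take $\psi=F_\delta$, for which both terms in \eqref{eq:chain} are nonnegative.

In the remaining case, take $\psi=\phi_{\delta/2}\le\phi_\delta$. Equality holds at $\nabla h(z_0)$. Near this point, $\psi=F_{\lambda(p,q)}$, where $\lambda(p,q)$ is the smooth zero from Step 1. It remains to check the sign of \eqref{eq:chain} for this $\psi$.

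\emph{Step 3: the Hessian of $\psi$.} Let $\mathsf A=\mathrm{diag}(\alpha_1,\dots,\alpha_1,\alpha_2)$ and $\zeta=(\zeta_x,\zeta_y)=\nabla\psi$. Since $\lambda$ is a critical point of $F_\lambda$,
\[
(p,q)=\mathsf A(\lambda)\zeta,\qquad\frac{|\zeta_x|^2}{R^2+\lambda}+\frac{\zeta_y^2}\lambda=1.
\]
Put $w=\big(\frac{\zeta_x}{R^2+\lambda},\frac{\zeta_y}\lambda\big)$. Differentiating the two relations gives $d(p,q)=\mathsf A\,d\zeta-\gamma w\,d\lambda$ and $|w|^2d\lambda=2w\cdot d\zeta$. It follows that
\[
\nabla^2\psi=\mathsf B^{-1},\qquad\mathsf B\coloneqq\mathsf A-2\gamma\frac{w\otimes w}{|w|^2}.
\]
The matrix $\mathsf B$ is a rank-one perturbation of a positive definite matrix, so it has $\d$ positive eigenvalues $b_1,\dots,b_\d$. By \eqref{eq:trace}, the remaining eigenvalue $b_0$ satisfies
\begin{equation}\label{eq:b0}
-b_0=b_1+\dots+b_\d+(\k-1)\alpha_2>0.
\end{equation}

In an orthonormal eigenbasis of $\mathsf B$, and using $\partial_q\psi=q/\alpha_2$, formula \eqref{eq:chain} reads
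\[
\Lc[\psi(\nabla h)]=\sum_{i<j}\Big(\frac1{b_i}+\frac1{b_j}\Big)H_{ij}^2+\Big(\sum_{i\ge1}\frac{H_{ii}^2}{b_i}+(\k-1)\frac{\kappa^2}{\alpha_2}-\frac{H_{00}^2}{|b_0|}\Big).
\]
The first sum is nonnegative, because $|b_0|\ge b_i$ for all $i\ge1$. Moreover, $-H_{00}=\sum_{i\ge1}H_{ii}+(\k-1)\kappa$. So the last bracket is nonnegative by the Cauchy--Schwarz inequality and \eqref{eq:b0}.
\end{proof}

\begin{prop}\label{prop:Riesz}
Let $\d-1\le\s<\d$. Let $\tilde\mu$ be a bounded probability density on $\R^{\d+1}$ with compact support in $\{y>0\}$, and let $\tilde h=\int G(\cdot,z')\,d\tilde\mu(z')$. Then
\[
\frac12\int|\nabla_x\tilde h|^2d\tilde\mu-\frac{\s+1}2\int\tilde h\,d\tilde\mu+e(1)\ge0.
\]
\end{prop}

\begin{proof}
We apply Lemma \ref{lem:removal} with the kernel \eqref{eq:G}, with $b=e$, and with $\frac12|p|^2$ in the role of $\Theta(p,q)$. Fix a nonzero $0\le\nu\le\tilde\mu$ of mass $m$, and let $K$ be the union of $\supp\nu$ and its reflection in $\{y=0\}$. The functions $h$ and $T$ are continuous on $\R^{\d+1}$, even in $y$, and $\Lc$-harmonic off $K$. The gradient $\nabla h$ is also continuous.

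Suppose that $\Psi\le-2\ep<0$ on $\supp\nu$, and hence on $K$. By \eqref{eq:alpha0}, $F_\delta(\nabla h)\to e'(m)+\frac12|\nabla_xh|^2$ uniformly on $K$ as $\delta\to0$. Since $\phi_\delta\le F_\delta$, we can fix $\delta$ such that
\[
P\coloneqq\phi_\delta(\nabla h)+T-(\s+1)h\le-\ep\qquad\text{on }K.
\]
At infinity, $h\sim m\g(|z|)$, $|\nabla h|\sim m|z|^{-\s-1}$ and $T=O(|z|^{-\s-1})$. So \eqref{eq:phiasy} gives $P=o(|z|^{-\s})$.

Choose $c>0$ with $ch\le\ep$ on $K$, and let $\eta>0$. We claim that $P+ch+\eta|z|^2$ has no local maximum off $K$. At such a point, we could replace $\phi_\delta$ by the function $\psi$ of Lemma \ref{lem:Kato}. This would give a smooth even function with a local maximum, whose image under $\Lc$ is at least $2\eta(\d+\k)>0$. That is impossible, whether or not $y=0$.

Thus, on a large ball $B_r$,
\[
P+ch\le\max\Big(0,\max_{\partial B_r}(P+ch)\Big)+\eta r^2 .
\]
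Letting $\eta\to0$ and then $r\to\infty$, we get $P+ch\le0$ everywhere. This contradicts $P+ch\sim cm\g(|z|)>0$ at infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:LSI}]
The Coulomb case follows from Proposition \ref{prop:Coulomb}. In the Riesz case, suppose first that $\mu\in C_c^\infty$, and apply Proposition \ref{prop:Riesz} to $\tilde\mu(x,y)=\mu(x)\,\ep^{-1}\indic_{[\ep,2\ep]}(y)$. For $y\in[\ep,2\ep]$, the function $\tilde h(\cdot,y)$ is an average of the convolutions of $\mu$ with the kernels $\g(\sqrt{|x|^2+\eta^2})$, $0\le\eta\le4\ep$. These kernels converge to $\g$ in $L^1_{\mathrm{loc}}$ as $\eta\to0$. Hence $\tilde h\to h_\mu$ and $\nabla_x\tilde h\to\nabla h_\mu$ uniformly on $\supp\tilde\mu$. This gives \eqref{eq:reduced}, and therefore \eqref{eq:LSI}.

For general $\mu$, we mollify. The mollified densities converge boundedly and almost everywhere, and their fields converge in $L^2_{\mathrm{loc}}$. So both sides of \eqref{eq:LSI} pass to the limit.

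Finally, if $\mu=\mu_\infty(\cdot-a)$, then $\nabla h_\mu+x=a$ on $\supp\mu$, and both sides of \eqref{eq:LSI} equal $\frac12|a|^2$.
\end{proof}

\subsection{Convergence to the Barenblatt profile}

\begin{proof}[Proof of Corollary \ref{cor:PDE}]
Let $\chi_\ep$ be an even, compactly supported mollifier. By \eqref{eq:MFss},
\[
\frac d{d\tau}\Big(\frac12\int\chi_\ep*h_{\bar\mu}\,d\bar\mu+\frac12\int|\xi|^2d\bar\mu\Big)=-\int(\chi_\ep*\nabla h_{\bar\mu}+\xi)\cdot(\nabla h_{\bar\mu}+\xi)\,d\bar\mu.
\]
Our assumptions allow us to let $\ep\to0$ in the time-integrated form of this identity. So $\tau\mapsto\Ec(\bar\mu^\tau)$ is absolutely continuous, with derivative $-\Dc(\bar\mu^\tau)$. Theorem \ref{thm:LSI} applies for almost every $\tau$, and Gr\"onwall's lemma gives the factor $e^{-2\tau}$. The solutions $\bar\mu^\tau=\mu_\infty(\cdot-e^{-\tau}a)$ give equality.
\end{proof}

\section{Generation of chaos for the planar Coulomb gas}\label{sec:chaos}

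In this section $\d=2$ and $\s=0$, so that $\Ec(\mu_\infty)=\frac38$. For a configuration of distinct points, we write $x_{ij}=x_i-x_j$ and $\av{a_i}=\frac1N\sum_ia_i$. We set
\[
f_i\coloneqq\frac1N\sum_{j\ne i}\nabla\g(x_{ij}),\qquad
\Wc_N\coloneqq\frac1{2N^2}\sum_{i\ne j}\g(x_{ij}),\qquad
A_N\coloneqq\av{|f_i|^2},\qquad
\Dc_N\coloneqq\av{|f_i+x_i|^2}.
\]
Since $\av{x_i\cdot f_i}=-\frac{N-1}{2N}$, we have
\begin{equation}\label{eq:DN}
\Dc_N=A_N-\frac{N-1}N+\av{|x_i|^2},\qquad\text{and in particular}\quad A_N\le\Dc_N+1.
\end{equation}

\subsection{A discrete inequality}

\begin{prop}\label{prop:discrete}
Let $\omega_i\coloneqq\frac4N\big(N+\sum_{j\ne i}|x_{ij}|^{-2}\big)^{1/2}$. Every configuration of distinct points satisfies
\[
\Ec_N-\frac38\le\frac12\Dc_N+4\av{\min(\omega_i,\omega_i^2)}.
\]
\end{prop}

\begin{proof}
Put $r_i=1/(N\omega_i)$. Then $r_i\le1$ and $r_i\le\frac14\min_{j\ne i}|x_{ij}|$, so the discs $B_i=B(x_i,r_i)$ are disjoint. Let $\mu$ be the density that spreads mass $1/N$ uniformly over each $B_i$. By Newton's theorem,
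\[
\Wc(\mu)=\Wc_N+\frac1{N^2}\sum_i\Big(\frac18-\frac12\log r_i\Big)\ge\Wc_N,
\]
and on $B_i$,
\[
\nabla h_\mu(x)=\frac1N\sum_{j\ne i}\nabla\g(x-x_j)-\frac{x-x_i}{Nr_i^2}.
\]
By the mean value property, the average of $\nabla h_\mu$ over $B_i$ is $f_i$. On $B_i$, the derivative of the sum is bounded by $\frac{16}{9N}\sum_{j\ne i}|x_{ij}|^{-2}\le\frac1{9Nr_i^2}$. Hence $|\nabla h_\mu-f_i|\le2\omega_i$ on $B_i$.

The function \eqref{eq:Huber} satisfies
\[
\Theta(p+v)\le\Theta(p)+\nabla\Theta(p)\cdot v+\min\big(\tfrac12|v|^2,2|v|\big).
\]
We take $p=f_i$ and average over $B_i$, so that the linear term vanishes. This gives
\[
\int\Theta(\nabla h_\mu)\,d\mu\le\tfrac12A_N+4\av{\min(\omega_i,\omega_i^2)}.
\]
Proposition \ref{prop:Coulomb} now yields $\Wc_N+\frac18\le\frac12A_N+4\av{\min(\omega_i,\omega_i^2)}$. We conclude with \eqref{eq:DN}.
\end{proof}

\subsection{Close pairs}

For $\ell>0$, put $n_i(\ell)\coloneqq\#\{j\ne i:|x_{ij}|\le\ell\}$ and $\theta_i(\ell)\coloneqq n_i(\ell)/(N\ell)$.

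\begin{lemma}\label{lem:Menger}
There is an absolute constant $C$ such that $\av{\theta_i(\ell)^2}\le CA_N$ for all $\ell>0$. Moreover,
\begin{equation}\label{eq:WA}
\Wc_N\le\tfrac14\log(1+A_N)+C.
\end{equation}
\end{lemma}

\begin{proof}
Identify $\R^2$ with $\mathbb C$. For a set $S$ of indices, expand the square below and use Melnikov's identity \cite{Mel95}:
\[
Q(S)\coloneqq\sum_{i\in S}\Big|\sum_{j\in S\setminus\{i\}}\frac1{x_{ij}}\Big|^2=\sum_{i\ne j\in S}\frac1{|x_{ij}|^2}+\sum_{\{i,j,l\}\subset S}\frac1{R_{ijl}^2}.
\]
Here $R_{ijl}\in(0,\infty]$ is the circumradius of the triangle $x_ix_jx_l$. All terms on the right are nonnegative. So for disjoint sets $S_1,S_2,\dots$ we have $\sum_aQ(S_a)\le N^3A_N$.

Suppose that $S$ indexes $n$ points in a square of side $4\ell$ with center $x_0$. Then
\[
\sum_{i\in S}(x_i-x_0)\cdot\sum_{j\in S\setminus\{i\}}\frac{x_{ij}}{|x_{ij}|^2}=\binom n2 .
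\]
By the Cauchy--Schwarz inequality, $n(n-1)^2\le C\ell^2Q(S)$. Every disc of radius $\ell$ lies in a square from one of four shifted grids of side $4\ell$. Summing over these squares gives $\sum_in_i(\ell)^2\le C\ell^2N^3A_N$, which is the first claim.

For the second claim, we use $\g(x)\le\log\frac1\ell+\int_0^\ell\indic_{|x|\le r}\frac{dr}r$. For $\ell\le1$, this gives
\[
\Wc_N\le\frac12\log\frac1\ell+\frac12\int_0^\ell\av{\theta_i(r)}\,dr\le\frac12\log\frac1\ell+C\ell\sqrt{A_N}.
\]
Take $\ell=(1+A_N)^{-1/2}$.
\end{proof}

For a probability density $F$ on $(\R^2)^N$, let $I(F)\coloneqq\frac1N\int|\nabla F|^2/F$ be its normalized Fisher information.

\begin{prop}\label{prop:noisy}
There is an absolute constant $C$ such that, for $N\ge2$ and every $F$ with $I(F)<\infty$,
\[
\E_F[\Ec_N]-\frac38\le\frac12\E_F[\Dc_N]+\frac CN+C\frac{(\log N)^2}N\sqrt{I(F)\big(2+\E_F[\Dc_N]\big)}.
\]
\end{prop}

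\begin{proof}
Below, $\ell$ and $\ell'$ range over $\{2^{-n}:n\ge0\}$. Consider the smooth vector fields
\[
v_i\coloneqq\frac1N\sum_{j\ne i}\frac{x_{ij}}{|x_{ij}|^2+\ell^2}.
\]
They satisfy
\[
\div_{x_i}v_i=\frac1N\sum_{j\ne i}\frac{2\ell^2}{(|x_{ij}|^2+\ell^2)^2}\ge\frac{\theta_i(\ell)}{2\ell},\qquad|v_i|\le1+2\sum_{\ell'\ge\ell}\theta_i(\ell').
\]
We integrate by parts and then use the Cauchy--Schwarz inequality, Lemma \ref{lem:Menger} and \eqref{eq:DN}. This gives
\begin{equation}\label{eq:Hardy}
\E_F\av{\theta_i(\ell)/\ell}\le2\sqrt{I(F)\,\E_F\av{|v_i|^2}}\le C\log(2/\ell)\sqrt{I(F)\big(2+\E_F[\Dc_N]\big)}.
\end{equation}

Next, we have $\omega_i\le\omega_i'+\omega_i''$, where
\[
\omega_i'\coloneqq\frac4N\Big(N+\sum_{j:\,|x_{ij}|>1/N}|x_{ij}|^{-2}\Big)^{1/2},\qquad\omega_i''\coloneqq\frac4N\sum_{j\ne i:\,|x_{ij}|\le1/N}|x_{ij}|^{-1}.
\]
Splitting both sums into dyadic annuli, we obtain
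\[
\min(\omega_i,\omega_i^2)\le4(\omega_i')^2+2\omega_i''\le\frac CN+C\sum_\ell\min\Big(\ell,\frac1N\Big)\frac{\theta_i(\ell)}\ell.
\]
Since $\sum_\ell\min(\ell,1/N)\log(2/\ell)\le C(\log N)^2/N$, the claim follows from \eqref{eq:Hardy} and Proposition \ref{prop:discrete}.
\end{proof}

\subsection{Closing the Gr\"onwall argument}

We now work with \eqref{eq:SDEss}, under the hypotheses of Theorem \ref{thm:chaos}. Constants may depend on $M$, but not on $N$, $\beta$, or the initial configuration otherwise.

We can write
\[
\Ec_N=\frac1{2N^2}\sum_{i\ne j}\Big(\g(x_{ij})+\frac{|x_i|^2+|x_j|^2}2\Big)+\frac1{2N}\av{|x_i|^2},
\]
and each bracket is nonnegative. So $\Ec_N\ge0$, and its sublevel sets are compact subsets of the space of configurations of distinct points. Since $\g$ is harmonic off the origin, It\^o's formula gives
\[
d\Ec_N=\Big(-\Dc_N+\frac2\beta\Big)d\tau+d\mathcal M,
\]
where $\mathcal M$ is a local martingale with quadratic variation $\frac2{\beta N}\int\Dc_N\,d\tau$.

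Stopping on the sublevel sets shows that the solution is global and has no collisions. It also shows that $\E\int_0^\tau\Dc_N<\infty$, so $\mathcal M$ is a true martingale. With $u(\tau)\coloneqq\E[\Ec_N]-\frac38$ and $D(\tau)\coloneqq\E[\Dc_N]$, we thus have
\begin{equation}\label{eq:du}
u'=-D+\frac2\beta\quad\text{a.e.},\qquad u\ge-\frac38.
\end{equation}
In the same way, the drift of $\av{|\xi_i|^2}$ is $-2\av{|\xi_i|^2}+\frac{N-1}N+\frac4\beta$. Hence
\begin{equation}\label{eq:M2}
\E\av{|\xi_i|^2}\le M+\tfrac32\qquad\text{for all }\tau\ge0.
\end{equation}

The next lemma shows that the initial state is forgotten after unit time. Let $F^\tau$ denote the law of the solution.

\begin{lemma}\label{lem:forget}
For all $\tau\ge1$,
\[
u(\tau)\le C,\qquad\int_\tau^{\tau+1}D\,d\tau'\le C,\qquad\int_\tau^{\tau+1}I(F^{\tau'})\,d\tau'\le C\beta\log\beta.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:WA}, \eqref{eq:DN}, \eqref{eq:M2} and Jensen's inequality, $u\le C_0+\frac14\log(2+D)$ with $C_0=C_0(M)$. Then \eqref{eq:du} gives $u'\le3-e^{4(u-C_0)}$. So $v=e^{-4(u-C_0)}$ satisfies $v'\ge4-12v$. It follows that $v\ge\frac14$ for $\tau\ge1$, whatever the value of $u(0)$. This proves the first bound, and the second follows by integrating \eqref{eq:du}.

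For the third bound, replace $\g$ by its convolution $\g_\ep$ with a smooth radial probability density supported in $B(0,\ep)$. Then $\g_\ep=\g$ outside $B(0,\ep)$, $\Delta\g_\ep\le0$, and $0\le-x\cdot\nabla\g_\ep\le1$. In particular, \eqref{eq:M2} still holds.

The regularized drift is linear up to a smooth term that is bounded with all its derivatives. For $\tau>0$, the regularized law $F_\ep^\tau$ therefore has a smooth positive density with Gaussian bounds. Its normalized entropy $S=\frac1N\int F_\ep^\tau\log F_\ep^\tau$ satisfies
\begin{equation}\label{eq:dS}
S'=-\frac1\beta I(F_\ep^\tau)+2+\frac1{N^2}\sum_{i\ne j}\E[\Delta\g_\ep(\xi_i-\xi_j)]\le-\frac1\beta I(F_\ep^\tau)+2.
\end{equation}
The Euclidean LSI in $\R^{2N}$ gives $I\ge4\pi e\cdot e^S\ge e^S$. Thus $(e^{-S})'\ge\frac1\beta-2e^{-S}$, and $S\le\log(3\beta)$ for $\tau\ge1$. On the other hand, comparison with a Gaussian and \eqref{eq:M2} give $S\ge-\log(\pi e(M+\frac32))$. Integrating \eqref{eq:dS} now yields the third bound for $F_\ep$.

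The two systems coincide until some pair of particles comes within distance $\ep$. Since there are no collisions, $F_\ep^\tau\to F^\tau$ in total variation as $\ep\to0$. We conclude by lower semicontinuity of $I$ and Fatou's lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:chaos}]
By \eqref{eq:du} and Proposition \ref{prop:noisy}, for almost every $\tau\ge1$,
\[
u'\le-2u+\frac2\beta+\mathsf e,\qquad\mathsf e(\tau)\coloneqq\frac CN+C\frac{(\log N)^2}N\sqrt{I(F^\tau)\big(2+D(\tau)\big)}.
\]
By Lemma \ref{lem:forget} and the Cauchy--Schwarz inequality, the integral of $\mathsf e$ over any unit interval in $[1,\infty)$ is at most $C(\log N)^2\sqrt{\beta\log\beta}/N$. Hence
\[
u(\tau)\le e^{-2(\tau-1)}u(1)+\frac1\beta+\int_1^\tau e^{-2(\tau-\tau')}\mathsf e(\tau')\,d\tau'\le C\Big(e^{-2\tau}+\frac1\beta+\frac{(\log N)^2\sqrt{\beta\log\beta}}N\Big).
\]
By \eqref{eq:ss}, $e^{2\tau}=2t+1$, and $t\ge4$ implies $\tau\ge1$. This proves \eqref{eq:chaos}.

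To prove \eqref{eq:linstat}, let $\mu$ be obtained by spreading each mass $1/N$ uniformly over the disc of radius $N^{-1/2}$ centered at $\xi_i$. Since $\g$ is superharmonic, this does not increase the interaction between distinct particles. Therefore $\Ec(\mu)\le\Ec_N+C(\log N)/N$. The Euler--Lagrange condition for $\mu_\infty$ gives
\[
\Ec(\mu)-\frac38\ge\frac1{4\pi}\|\nabla h_\mu-\nabla h_{\mu_\infty}\|_{L^2}^2.
\]
Finally, $\int\varphi\,d(\mu-\mu_\infty)=\frac1{2\pi}\int\nabla\varphi\cdot(\nabla h_\mu-\nabla h_{\mu_\infty})$, so
\[
\Big|\av{\varphi(\xi_i)}-\int\varphi\,d\mu_\infty\Big|\le N^{-1/2}\|\nabla\varphi\|_{L^\infty}+\frac1{2\pi}\|\nabla\varphi\|_{L^2}\|\nabla h_\mu-\nabla h_{\mu_\infty}\|_{L^2}.
\]
Squaring, taking expectations and using \eqref{eq:chaos} gives \eqref{eq:linstat}.
\end{proof}

\begin{thebibliography}{GLNW26}

\bibitem[BM26]{BM26} S. Becker and A. Menegaki, \emph{Spectral gaps for mean-field Coulomb gases}, arXiv:2608.21215.

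\bibitem[BLL12]{BLL12} A. L. Bertozzi, T. Laurent, and F. L\'eger, \emph{Aggregation and spreading via the Newtonian potential: the dynamics of patch solutions}, Math. Models Methods Appl. Sci. 22 (2012).

\bibitem[Bia03]{Bia03} P. Biane, \emph{Logarithmic Sobolev inequalities, matrix models and free entropy}, Acta Math. Sin. (Engl. Ser.) 19 (2003).

\bibitem[BIK15]{BIK15} P. Biler, C. Imbert, and G. Karch, \emph{The nonlocal porous medium equation: Barenblatt profiles and other weak solutions}, Arch. Ration. Mech. Anal. 215 (2015).

\bibitem[BCF18]{BCF18} F. Bolley, D. Chafa\"i, and J. Fontbona, \emph{Dynamics of a planar Coulomb gas}, Ann. Appl. Probab. 28 (2018).

\bibitem[BJW19]{BJW19} D. Bresch, P.-E. Jabin, and Z. Wang, \emph{On mean-field limits and quantitative estimates with a large class of singular kernels: application to the Patlak--Keller--Segel model}, C. R. Math. Acad. Sci. Paris 357 (2019).

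\bibitem[CS07]{CS07} L. Caffarelli and L. Silvestre, \emph{An extension problem related to the fractional Laplacian}, Comm. Partial Differential Equations 32 (2007).

\bibitem[CV11a]{CV11a} L. Caffarelli and J. L. V\'azquez, \emph{Nonlinear porous medium flow with fractional potential pressure}, Arch. Ration. Mech. Anal. 202 (2011).

\bibitem[CV11b]{CV11b} L. Caffarelli and J. L. V\'azquez, \emph{Asymptotic behaviour of a porous medium equation with fractional diffusion}, Discrete Contin. Dyn. Syst. 29 (2011).

\bibitem[CHSV15]{CHSV15} J. A. Carrillo, Y. Huang, M. C. Santos, and J. L. V\'azquez, \emph{Exponential convergence towards stationary states for the 1D porous medium equation with fractional pressure}, J. Differential Equations 258 (2015).

\bibitem[Cha26]{Cha26} D. Chafa\"i, \emph{An optimal Poincar\'e inequality for the complex Ginibre log-gas}, arXiv:2608.19358.

\bibitem[CHM18]{CHM18} D. Chafa\"i, A. Hardy, and M. Ma\"ida, \emph{Concentration for Coulomb gases and Coulomb transport inequalities}, J. Funct. Anal. 275 (2018).

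\bibitem[Due16]{Due16} M. Duerinckx, \emph{Mean-field limits for some Riesz interaction gradient flows}, SIAM J. Math. Anal. 48 (2016).

\bibitem[ENV14]{ENV14} V. Eiderman, F. Nazarov, and A. Volberg, \emph{The $s$-Riesz transform of an $s$-dimensional measure in $\R^2$ is unbounded for $1<s<2$}, J. Anal. Math. 122 (2014).

\bibitem[GLNW26]{GLNW26} A. Guillin, W. Liu, B. Nectoux, and L. Wu, \emph{From one particle to $N$ particles: uniform transport-information and log-Sobolev inequalities for Coulomb gases on the torus}, arXiv:2610.35350.

\bibitem[HHLT08]{HHLT08} M. Hoffmann-Ostenhof, T. Hoffmann-Ostenhof, A. Laptev, and J. Tidblom, \emph{Many-particle Hardy inequalities}, J. Lond. Math. Soc. 77 (2008).

\bibitem[LP09]{LP09} M. Ledoux and I. Popescu, \emph{Mass transportation proofs of free functional inequalities, and free Poincar\'e inequalities}, J. Funct. Anal. 257 (2009).

\bibitem[LG26]{LG26} J. Lee and P. Ghosal, \emph{Uniform-in-time and uniform-in-temperature particle approximations of Coulomb MMD flows}, arXiv:2610.15950.

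\bibitem[Mel95]{Mel95} M. S. Melnikov, \emph{Analytic capacity: discrete approach and curvature of measure}, Sb. Math. 186 (1995).

\bibitem[Ros26]{Ros26} M. Rosenzweig, \emph{Uniform logarithmic Sobolev inequalities for the 2D Coulomb gas at the diffusive temperature scale}, arXiv:2608.24863.

\bibitem[RS23]{RS23} M. Rosenzweig and S. Serfaty, \emph{Modulated logarithmic Sobolev inequalities and generation of chaos}, arXiv:2307.07587.

\bibitem[RS24]{RS24} M. Rosenzweig and S. Serfaty, \emph{Relative entropy and modulated free energy without confinement via self-similar transformation}, arXiv preprint, February 2024.

\bibitem[Ser20]{Ser20} S. Serfaty, \emph{Mean field limit for Coulomb-type flows}, with an appendix by M. Duerinckx and S. Serfaty, Duke Math. J. 169 (2020).

\bibitem[SV14]{SV14} S. Serfaty and J. L. V\'azquez, \emph{A mean field equation as limit of nonlinear diffusions with fractional Laplacian operators}, Calc. Var. Partial Differential Equations 49 (2014).

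\bibitem[SW60]{SW60} E. M. Stein and G. Weiss, \emph{On the theory of harmonic functions of several variables. I}, Acta Math. 103 (1960).

\bibitem[Voi98]{Voi98} D. Voiculescu, \emph{The analogues of entropy and of Fisher's information measure in free probability theory. V}, Invent. Math. 132 (1998).

\bibitem[Wei53]{Wei53} A. Weinstein, \emph{Generalized axially symmetric potential theory}, Bull. Amer. Math. Soc. 59 (1953).

\end{thebibliography}

\end{document}
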